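\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,mdframed,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bd}{\partial}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ham}{\mathrm{H}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title[Finitely many leaves and complex cobordism]{Poisson structures with finitely many leaves and complex cobordism}
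\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed, simply connected manifolds of dimension other than four carry a Poisson structure with \emph{finitely many symplectic leaves} and no holonomy. They are the even-dimensional ones which are orientable for complex cobordism. In dimensions $6$, $8$ and $10$ the condition on holonomy can be dropped.

The first part of the paper finds the obstructions. It shows in particular that a Poisson manifold with finitely many leaves, whatever its holonomy, has vanishing odd integral Stiefel-Whitney classes.

The second part attaches handles of even index to Poisson manifolds. As a result, closed, simply connected manifolds of dimension other than four without odd cohomology carry analogues of the Bruhat-Poisson structure.

The third part attaches handles of odd index, by gauge-transforming a pullback Dirac structure one leaf at a time, and proves the general existence theorem.
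\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A symplectic manifold is a Poisson manifold with a single leaf, and a mild way to allow singularities is to ask for finitely many. The classical compact examples come from Lie theory: flag manifolds, whose leaves are the Bruhat cells \cite{LW}, and toric varieties, whose leaves are the orbits of a complex torus \cite{Ca}. Brambila, Frejlich and Mart\'inez Torres \cite{BFM} apply their theory of Poisson submersions to combine the two into associated bundles. All these constructions rest on a group action. With no symmetry, Cavalcanti and M\u{a}rcu\c{t} \cite{CM} put a generically symplectic Poisson structure on every even-dimensional manifold, but it vanishes in codimension one and so has uncountably many leaves. This leaves the basic existence problem:

\medskip
\begin{mdframed}
{\bf Question:} Which closed manifolds carry a Poisson structure with finitely many symplectic leaves?
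\end{mdframed}
\medskip

Such a manifold is clearly even-dimensional and orientable. It turns out that there are many more constraints (Theorem \ref{thm:SW}):

\begin{theorem*}
If $M$ carries a Poisson structure with finitely many leaves, then all its integral Stiefel-Whitney classes $\mathrm{W}_{2j+1}(M)$ vanish. In particular, $M$ is $\mathrm{spin}^c$.
\end{theorem*}

A Poisson structure with finitely many leaves is integrated by a holonomy groupoid \cite{De}, and we say that it has {\bf no holonomy} if the isotropy groups of this groupoid are connected. That is automatic when the leaves are simply connected. A manifold is {\bf $\MU$-orientable} if its tangent bundle has a Thom class in complex cobordism. Our main result is Theorem \ref{thm:main}:

\begin{theorem*}
For a closed, simply connected manifold $M$ of dimension other than four, the following assertions are equivalent:
\begin{enumerate}[i)]
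\item $M$ carries a Poisson structure with finitely many leaves and no holonomy.
\item $M$ is even-dimensional and $\MU$-orientable.
\item $M$ is even-dimensional, and receives a map of degree one from a closed, stably complex manifold.
\end{enumerate}
\end{theorem*}

The answer thus depends only on the homotopy type of $M$. It does \emph{not} require an almost complex structure, even stably or on the complement of a point (Example \ref{ex:HP}). In low dimensions the two theorems together remove the hypothesis on holonomy (Corollary \ref{cor:low}):

\begin{corollary*}
A closed, simply connected manifold of dimension $6$, $8$ or $10$ carries a Poisson structure with finitely many leaves exactly when $\mathrm{W}_3=0$ and $\mathrm{W}_7=0$.
\end{corollary*}

Along the way we characterize the manifolds which, like flag manifolds, are decomposed into cells by a Poisson structure (Theorem \ref{thm:cells}):

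\begin{theorem*}
A closed manifold $M$ of dimension other than four carries a Poisson structure with finitely many leaves, all contractible, exactly when it is simply connected and $H^{\mathrm{odd}}(M;\Z)=0$. The leaves may then be taken to be standard symplectic vector spaces.
\end{theorem*}

Complex cobordism enters because a vector bundle is $\MU$-orientable exactly when it is pulled back from a complex with only even cells. Given a Poisson structure without holonomy, we find a space with only even cohomology over which $TM$ is defined: the classifying space of the groupoid of $1$-jets of Lagrangian bisections.

In the other direction, we thicken a complex with even cells to a Poisson manifold $X$ with one leaf for each cell. A map $M\to X$ transverse to the leaves induces a Dirac structure on $M$. We gauge-transform it into a Poisson structure with convex boundary on the union of the handles of index at most $\dim M-3$. The remaining handles have even index, and each contributes one more leaf.

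On individual leaves we use the flexibility theorems of Borman-Eliashberg-Murphy \cite{BEM}, Casals-Pancholi-Presas \cite{CPP} and Eliashberg-Murphy \cite{EM}. The last of these needs an overtwisted concave boundary, which cannot be filled symplectically. We therefore apply it in codimension two, where overtwisted submanifolds are abundant, and thicken the result. The device of letting a homogeneous Poisson structure vanish to infinite order at infinity is taken from \cite{CM}, where it is traced to Waldmann and Weinstein.

The obstructions hold in every dimension and for every fundamental group. The existence theorem does not treat dimension four, apart from Theorem \ref{thm:cells}, or manifolds which are not simply connected. We do not know whether the hypothesis on holonomy is needed in dimensions $12$ and higher.

\medskip
\noindent{\bf Conventions.} Ambient manifolds are connected, but submanifolds need not be. We write $\Ham_h=\pi^\sharp(\dd h)$, and $\omega$ for the symplectic form on the leaves, with signs such that $\bd_x\wedge\bd_y$ corresponds to $\dd x\wedge\dd y$. A submanifold is \emph{framed} if its normal bundle is trivialized. For Dirac structures, Poisson transversals and symplectic groupoids, see \cite{CFM}. For orientations in generalized cohomology, see \cite{Ru}.

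\section{Obstructions}\label{sec:obstructions}

Let $(M,\pi)$ have finitely many leaves. The open leaves are dense, so $\dim M$ is even. A non-empty closed union of leaves is a countable union of compact plaques, and by Baire's theorem one of these plaques has interior points in it. Moving by Hamiltonian flows, we see that the corresponding leaf is embedded and relatively open. Hence there is a filtration by open sets
\begin{equation}\label{eq:filtration}
\varnothing=O_0\subset O_1\subset\dots\subset O_l=M,\qquad O_a\setminus O_{a-1}\ \text{ an embedded leaf.}
\end{equation}

\subsection{Stiefel-Whitney classes}

The kernel of $\pi^\sharp$ is the union of the conormal bundles of the leaves, so it has the same dimension as $M$. This dimension count is familiar in the algebraic setting \cite{ES}. Here it has the following consequence.

\begin{lemma}\label{lem:coframes}
Let $(M^{2m},\pi)$ have finitely many leaves, and let $0\le j\le m$. There are an open set $U_j\subset M$, whose complement is a countable union of immersed submanifolds of codimension at least $2j+2$, and a trivial subbundle $F_j\subset T^*U_j$ of rank $2m-2j$ on which $\pi$ is nondegenerate.
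\end{lemma}
\begin{proof}
Set $U_m=M$ and $F_m=0$, and argue by descending induction. The $\pi$-orthogonal $E$ of $F_{j+1}$ is a complement to $F_{j+1}$ of rank $2j+2$, and the kernel of $\pi|_E$ is $\ker\pi^\sharp$. For each leaf $S$, the conormal bundle $N^*S|_{U_{j+1}}$ is an immersed submanifold of $E$ of dimension $2m$, that is, of codimension $2j+2$. Choose a section $\xi$ of $E$ transverse to all of these, and let $U_j$ be the set where $\pi^\sharp(\xi)\neq0$. Over $U_j$ there is a section $\zeta$ of $E$ with $\pi(\xi,\zeta)=1$, and we put $F_j=F_{j+1}\oplus\langle\xi,\zeta\rangle$.
\end{proof}

By general position, any map into $M$ from a polyhedron of dimension at most $2j+1$ can be deformed into $U_j$.

\begin{theorem}\label{thm:SW}
A Poisson manifold $M$ with finitely many leaves is orientable, and $\mathrm{W}_{2j+1}(M)\in H^{2j+1}(M;\Z)$ vanishes for all $j$.
\end{theorem}
\begin{proof}
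By Lemma \ref{lem:coframes}, over the $(2j+1)$-skeleton $TM$ is the sum of a trivial bundle and a bundle $E$ of rank $2j$. For $j=0$ this says that $M$ is orientable. In general, $w_{2j}$ restricts on the skeleton to the reduction of the Euler class of $E$, so its Bockstein $\mathrm{W}_{2j+1}$ restricts to zero. Restriction to the skeleton is injective in degree $2j+1$.
\end{proof}

\begin{example}
\emph{A simply connected, even-dimensional manifold on which every Poisson structure has infinitely many leaves.} The Wu manifold $\mathrm{SU}_3/\mathrm{SO}_3$ has $w_3\ne0$, and hence so does $(\mathrm{SU}_3/\mathrm{SO}_3)\times S^3$.
\end{example}

\subsection{Holonomy}

The anchor of $T^*M$ is injective on a dense open set. By a theorem of Debord \cite{De}, $T^*M$ is therefore integrated by a unique source-connected Lie groupoid $\Hh=\Hh(M)$ in which the only local bisections inducing the identity are the units. This {\bf holonomy groupoid} is a quotient of every source-connected integration. It need not be Hausdorff, but its source fibres are.

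The groupoid $\Hh$ is symplectic. Indeed, it is an \'etale quotient of the source-simply connected integration, and the local push-forwards of the symplectic form of the latter agree. For over the open leaves they all equal the difference of the pullbacks of $\omega$ by source and target.

\begin{definition}
A Poisson structure with finitely many leaves has {\bf no holonomy} if the isotropy groups $\Hh_x$ are connected.
\end{definition}

This holds as soon as \emph{some} integration of $T^*M$ has connected isotropy groups. Also, $\Hh_x$ is connected whenever the leaf through $x$ is simply connected, since the source fibre is a connected principal $\Hh_x$-bundle over that leaf.

\begin{lemma}\label{lem:contractible}
If $\pi$ has finitely many leaves and no holonomy, then the groups $\Hh_x$ are contractible.
\end{lemma}
\begin{proof}
A connected Lie group which contains no circle is contractible. So suppose that $T\subset\Hh_x$ is a circle. Let $S$ be the leaf through $x$, and $\g=N_x^*S$ the Lie algebra of $\Hh_x$. Choose a prime $p$ so large that an element $g\in T$ of order $p$ has the same fixed vectors in $\g$ as $T$.

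The set $I=\{h\in\Hh\mid \mathbf{s}(h)=\mathbf{t}(h),\ h^p=1\}$ is the fixed locus of the cyclic permutation acting on the manifold $Q$ of composable $p$-tuples whose product is a unit. So $I$ is a manifold near each of its points, and $\Hh$ acts on it by conjugation. At $(g,\dots,g)$, the normal space to $Q|_S$ in $Q$ is $\g^*$, and the permutation acts on it as $g^{\pm1}$ does in the coadjoint representation. Homomorphisms from a finite group to a Lie group are locally rigid, so the fixed locus in $Q|_S$ is, near $g$, the conjugacy class $\mathcal{O}$ of $g$. Thus the normal space to $\mathcal{O}$ in $I$ is $(\g^*)^g$, on which $T$ acts trivially, and near $g$
\[
\dim I=(\dim S+\dim\g-\dim\g^g)+\dim(\g^*)^g=\dim M .
\]
By rigidity again, $I$ consists of countably many conjugacy classes. The class of $h$ has dimension $\dim M$ minus the dimension of the centralizer of $h$. Hence elements with discrete centralizer are dense near $g$.

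Restrict the action groupoid $\Hh\ltimes I$ to a small slice $D\subset I$ transverse to $\mathcal{O}$ at $g$, and trivialize its Lie algebroid as $D\times\g^g$. Its anchor $a$ is injective on a dense set. Let $e(y,v)$ be the time-one flow, from the unit at $y$, of the right-invariant vector field of the constant section $v$. Take $\xi\ne0$ in the Lie algebra of $T$ with $\exp\xi=1$. Since $\xi$ is central in $\g^g$, the map $e$ is a local diffeomorphism at $(g,\xi)$. So there is a smooth map $v$ with $v(g)=\xi$ and $e(y,v(y))=1_y$. In particular, $y$ is a $1$-periodic point of the vector field $a(v(y))$.

We conclude by bounding periods, as in \cite{De2}. The vector field $a(\xi)$ vanishes to second order at $g$, because $T$ acts trivially on $T_gD$. For $y$ close to $g$, the field $a(v(y))$ is therefore $C^1$-small on a ball which contains the orbit of $y$. But a non-constant periodic orbit of a vector field with Lipschitz constant $\ell$ has period at least $2\pi/\ell$ \cite{Yo}. So $v(y)\neq0$ lies in the kernel of the anchor at $y$, for all $y$ near $g$. This is a contradiction.
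\end{proof}

\subsection{Complex cobordism}

The homotopy groups of $\MU$ lie in even degrees. So the obstructions to lifting the integral Thom class of an oriented bundle over a space $B$ to complex cobordism lie in the groups
\begin{equation}\label{eq:obstructions}
H^{2k+1}(B;\pi_{2k}\MU),\qquad k\geq1 .
\end{equation}
In particular, if $H^{\mathrm{odd}}(B;A)=0$ for all abelian groups $A$, then every vector bundle over $B$ is $\MU$-orientable.

\begin{theorem}\label{thm:necessary}
A Poisson manifold with finitely many leaves and no holonomy is $\MU$-orientable.
\end{theorem}
\begin{proof}
Let $\Gg\subset J^1\Hh$ consist of the pairs $(h,\Lambda)$, where $\Lambda\subset T_h\Hh$ is a Lagrangian subspace transverse to the source and target fibres. This is an open subset of the Lagrangian Grassmann bundle of $\Hh$ which meets every fibre. It is a subgroupoid, because the symplectic form is multiplicative. Thus $\Gg\rightrightarrows M$ is a Lie groupoid whose orbits are the leaves. It acts linearly on $TM$ by $\dd\mathbf{t}\circ(\dd\mathbf{s}|_\Lambda)^{-1}$, so the classifying map of $TM$ factors through the classifying space $B\Gg$. It suffices to show that $H^{\mathrm{odd}}(B\Gg;A)=0$ for all $A$.

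Let $S$ be the leaf through $x$, of dimension $2d$, and let $K$ be the kernel of the surjection $\Gg_x\to\Hh_x$. In $T_{1_x}\Hh$, the subspaces $E_s=\ker\dd\mathbf{s}$ and $E_t=\ker\dd\mathbf{t}$ are symplectic orthogonals, and meet in the isotropy algebra $\g$. The reduction of $T_{1_x}\Hh$ by $\g$ is $E_s/\g\oplus E_t/\g\simeq T_xS\oplus\overline{T_xS}$. A Lagrangian $\Lambda$ belongs to $K$ exactly when $\Lambda\cap\g=0$ and its reduction is the graph of a linear symplectomorphism. The Lagrangians with $\Lambda\cap\g=0$ and given reduction form a Euclidean space. So $K\to\mathrm{Sp}(T_xS)$ is a homotopy equivalence, and by Lemma \ref{lem:contractible} so is $K\to\Gg_x$. Since $\Gg|_S$ is transitive,
\[
B(\Gg|_S)\simeq B\Gg_x\simeq B\mathrm{U}_d .
\]
Now let $S=O_a\setminus O_{a-1}$ in \eqref{eq:filtration}. Its codimension $c$ is even, and it is invariantly coorientable because $\Gg_x$ is connected. We get a Gysin sequence
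\[
H^{k-c}(B(\Gg|_S);A)\longrightarrow H^k(B(\Gg|_{O_a});A)\longrightarrow H^k(B(\Gg|_{O_{a-1}});A),
\]
and the claim follows by induction on $a$.

It does no harm here that the manifolds in the nerve of $\Gg$ may fail to be Hausdorff. They are locally contractible, so their singular cohomology is sheaf cohomology \cite{Pe}, and the Gysin sequence comes from the local computation of cohomology with supports in a closed submanifold.
\end{proof}

For the converse we need to know that every $\MU$-orientable manifold arises from a space with even cells.

\begin{proposition}\label{pro:even}
For a closed manifold $M$ of dimension $2n$, the following are equivalent:
\begin{enumerate}[i)]
\item $M$ is $\MU$-orientable;
\item $M$ is orientable, and receives a map of degree one from a closed, stably complex manifold;
\item $TM$ is the pullback of a vector bundle over a finite CW complex with one $0$-cell and no odd cells.
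\end{enumerate}
\end{proposition}
\begin{proof}
By Atiyah duality, i) says that the fundamental class lifts to the complex bordism group $\MU_{2n}(M)$ \cite[Chapter V]{Ru}, which is ii). By \eqref{eq:obstructions}, iii) implies i).

Assume i). Let $B\to B\mathrm{SO}_{2n}$ be the fibration which classifies oriented bundles with a compatible $\MU$-orientation, so that $TM$ is pulled back from $B$. Its fibre is a component of $\Omega^\infty\MU$, and $B$ is simply connected and of finite type. By Wilson's theorem \cite{Wi,RW}, the homology of this fibre is free and lies in even degrees. Therefore
\[
B'=B\times_{B\mathrm{SO}_{2n}}B\mathrm{U}_n,
\]
which fibres over $B\mathrm{U}_n$ with the same fibre, has no odd cohomology.

We claim that $H^*(B;\mathbb{F}_p)\to H^*(B';\mathbb{F}_p)$ is injective for every prime $p$. Consider the Eilenberg-Moore spectral sequence
\[
\mathrm{Tor}_{H^*(B\mathrm{SO}_{2n})}\big(H^*(B),H^*(B\mathrm{U}_n)\big)\Longrightarrow H^*(B').
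\]
For $p$ odd, $H^*(B\mathrm{U}_n)$ is free over $H^*(B\mathrm{SO}_{2n})$, and the claim follows. For $p=2$, it is the quotient by the regular sequence $w_3,w_5,\dots,w_{2n-1}$. These classes vanish on $B$, because odd Steenrod squares kill the Thom class of $\MU$. By the Koszul resolution, the Tor algebra is a free $H^*(B)$-module, generated as an algebra in homological degrees $0$ and $1$. So the spectral sequence collapses, and the claim follows again.

Hence the integral homology of $B$ is free and lies in even degrees, and $B$ has a CW model with one $0$-cell and no odd cells \cite[Proposition 4C.1]{Ha}. The image of $M$ lies in a finite subcomplex.
\end{proof}

\section{Handles of even index}\label{sec:even}

\subsection{Induced structures}

\begin{definition}
A {\bf Poisson-Liouville manifold} is a Poisson manifold $(X,\pi)$ with a vector field $Z$ such that $\mathscr{L}_Z\pi=-\pi$, and such that for each $r$ the points where $\pi$ has rank $2r$ form a submanifold of dimension $2r$. It is a {\bf domain} if it is compact and $Z$ points outwards along its (possibly empty) boundary.
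\end{definition}

The flow $\phi^t$ of $Z$ preserves the rank. So $Z$ is tangent to the leaves, and on each of them $\lambda=\iota_Z\omega$ is a primitive of $\omega$.

We call a map $f\colon P\to X$ {\bf transverse} if $f$ and $f|_{\bd P}$ are transverse to all leaves. A submanifold of $P$ is transverse if the restriction of $f$ to it is. The {\bf strata} of $P$ are the components of the preimages of leaves. They are the leaves of the Dirac structure $f^!\mathrm{Gr}(\pi)$. The strata of a given dimension form a submanifold, and those of dimension at most $d$ form a closed set. A two-form $\eta$ on $P$ is {\bf admissible} at $x$ if $f^*\omega+\eta$ is nondegenerate at $x$ on the stratum through $x$.

\begin{lemma}\label{lem:induced}
Admissibility is an open condition on $(x,\eta_x)$. Where $\dd\beta$ is admissible, $P$ has a Poisson-Liouville structure $(\pi_P,Z_P)$ whose leaves are the strata, with primitives $f^*\lambda+\beta$. Moreover,
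\begin{equation}\label{eq:ZP}
f_*Z_P=Z+\pi^\sharp(\xi)
\end{equation}
for a smooth section $\xi$ of $f^*T^*X$.
\end{lemma}
\begin{proof}
Equip $T_xP\oplus T^*_xP$ with its canonical symplectic form. The subspace of $T_{f(x)}X\times(T_xP\oplus T_x^*P)$ formed by the vectors $(f_*v,v,\frac12\iota_v\eta)$ is transverse to the leaf. It meets the leaf symplectically exactly when $\eta$ is admissible at $x$. So admissibility says that the product bivector is nondegenerate on the annihilator of this subspace, which is an open condition.

Likewise, where $\dd\beta$ is admissible, $(f,\beta)\colon P\to X\times T^*P$ embeds $P$ as a Poisson transversal. Let $\pi_P$ be the induced Poisson structure, and let $Z_P$ be the tangential component of the Liouville field of the product in the canonical splitting along a Poisson transversal. On each stratum $Z_P$ is dual to $f^*\lambda+\beta$, whence $\mathscr{L}_{Z_P}\pi_P=-\pi_P$. Projecting the splitting to $X$ gives \eqref{eq:ZP}.
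\end{proof}

\begin{remark}\label{rem:tools}
Two elementary facts will be used repeatedly.
\begin{enumerate}[a)]
\item \emph{Cutting off.} Let $\eta$ be admissible on $P$, and let $\eta_s$, $s\in[0,1]$, be an admissible homotopy of $\eta$ along a compact set. By openness it extends to a neighbourhood. For a suitable bump function $\chi$, the form $x\mapsto\eta_{\chi(x)}(x)$ is then admissible on $P$, and equals $\eta_1$ near the compact set.
\item \emph{Isotopies.} The pairs $(v,\xi)$ with $f_*v=\pi^\sharp(\xi)$ form a vector bundle over $P$, whose sections give vector fields tangent to all strata. So a compactly supported isotopy of one stratum extends to an isotopy of $P$ which preserves all strata. The flows of such fields also give collars, and tubular neighbourhoods of compact, framed, transverse submanifolds, in which the strata are products.
\end{enumerate}
\end{remark}

\subsection{Poisson transversals in cones}

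A {\bf cone} is a Poisson-Liouville manifold $\R\times Y$, with $Y$ closed and $Z=\bd_t$. Its locus of rank $2r$ is the symplectization of a contact manifold $Y_r\subset Y$ of dimension $2r-1$. The boundary of a domain $W$ determines a cone, whose negative half is embedded in $W$ by the flow. Attaching the positive half gives the {\bf completion} of $W$.

Let $N\subset Y$ be a closed submanifold of codimension two, with conormal frame $(\theta_1,\theta_2)$. We call $N$ {\bf positive} if $\pi(\theta_1,\theta_2)>0$ along $\R\times N$. Then $\R\times N$ is a Poisson transversal, and is itself a cone. Equivalently, $N$ meets every $Y_r$ transversally in a contact submanifold, whose symplectic coorientation is the given one. The following is a homogeneous form of Weinstein's splitting argument (cf. \cite{FM}).

\begin{lemma}\label{lem:split}
If $N$ is positive, a neighbourhood of $\R\times N$ is isomorphic to a neighbourhood of the zero section in $(\R\times N)\times\R^2$, with
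\[
\pi=\pi_{\R\times N}+\bd_x\wedge\bd_y,\qquad Z=\bd_t+\tfrac12(x\bd_x+y\bd_y).
\]
The frame $(\dd x,\dd y)$ is homotopic to the given one.
\end{lemma}
\begin{proof}
Let $x_0,y_0$ be defining functions for $N$ which induce the frame, and put $x=e^{t/2}x_0$. Then $\Ham_x$ is transverse to $\{y_0=0\}$ near $\R\times N$, and $[Z,\Ham_x]=-\frac12\Ham_x$. Let $y$ be the solution of $\{x,y\}=1$ which vanishes on $\{y_0=0\}$. The function $Zy-\frac12y$ also vanishes there and is killed by $\Ham_x$, so it is zero. The commuting flows of $\Ham_x=\bd_y$ and $\Ham_y=-\bd_x$ give a product chart in which $\pi$ splits. Finally, $Z-\frac12(x\bd_x+y\bd_y)$ commutes with both flows, and equals $\bd_t$ on the zero section.
\end{proof}

A \emph{formal isocontact embedding} between cooriented contact manifolds is an embedding, together with a homotopy of its differential, through monomorphisms, to one which pulls back the contact hyperplanes and their conformal symplectic class to the given ones. We use the following results.

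\begin{theorem}[\cite{BEM,CPP}]\label{thm:contact}\
\begin{enumerate}[a)]
\item An almost contact structure in dimension at least $3$ which is contact outside a compact set is homotopic, with compact support, to a contact structure. The latter may be taken overtwisted on any finitely many given components.
\item A proper formal isocontact embedding of codimension two, into a manifold of dimension at least $5$, which is genuine outside a compact set, is isotopic with compact support to an isocontact embedding.
\end{enumerate}
\end{theorem}

Item b) is the relative form of \cite[Theorem 2]{CPP}. As in that paper, Gromov's theorem for open manifolds reduces it to the case of a disc relative to its boundary, which is \cite[Theorem 8]{CPP}. In dimension $3$ we use instead that an oriented curve can be isotoped to a positively transverse one, relative to the part where it already is \cite[Section 3.3]{Ge}. The formal data will always come from:

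\begin{lemma}\label{lem:formal}
Let $L$ be either a manifold of dimension $2d-1$, or a connected manifold of dimension $2d$ with non-empty boundary. Let $F\subset E$ be oriented bundles over $L$ of ranks $2d$ and $2d+2$, and let $\sigma$ be a positively oriented nondegenerate two-form on $E$. If $\sigma|_F$ is nondegenerate and positively oriented outside a compact set, then a compactly supported homotopy of $\sigma$ through nondegenerate forms makes it so everywhere.
\end{lemma}
\begin{proof}
Fibrewise, the pair formed by all forms and by the good ones is equivalent to $(\mathrm{SO}_{2d+2}/\mathrm{U}_{d+1},\mathrm{SO}_{2d}/\mathrm{U}_d)$. The first space fibres over $S^{2d}$ with the second as fibre, so the pair is $(2d-1)$-connected. The obstructions lie in the compactly supported cohomology of $L$ in degrees at least $2d$, which vanishes for all local coefficients.
\end{proof}

\begin{proposition}\label{pro:transversal}
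Let $\R\times Y$ be a cone, and let $N\subset Y$ be a closed, framed, transverse submanifold of codimension two. An isotopy of $Y$ which preserves the strata makes $N$ positive. If $N$ has finitely many strata, those of dimension at least $3$ can be made overtwisted.
\end{proposition}
\begin{proof}
Put $N_r=N\cap Y_r$, and note that $N_1$ is empty. Suppose that $N$ is positive along $N_s$ for all $s<r$. Positivity is an open condition, so $N$ is positive along $N_r$ outside a compact subset of $N_r$. If $r=2$, we make the curves $N_2$ positively transverse.

If $r\geq3$, apply Lemma \ref{lem:formal} to $T(\R\times N_r)\subset T(\R\times Y_r)$ over $N_r$. Write the resulting homotopy as $G_s^*\omega$, for compactly supported bundle automorphisms $G_s$ with $G_0=\mathrm{id}$. The symplectic group is transitive on non-zero vectors, so we may assume that $G_s$ fixes $\bd_t$. Then $G_s$ descends to $TY_r$, and turns the inclusion of $N_r$ into a formal isocontact embedding of an almost contact manifold. Theorem \ref{thm:contact} a) makes the structure on $N_r$ contact, and overtwisted if required. Theorem \ref{thm:contact} b) then makes the embedding isocontact.

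In both cases the isotopy has compact support in $Y_r$. It extends to an isotopy of $Y$ which preserves the strata and is constant near the lower ones, and this completes the inductive step.
\end{proof}

\subsection{Attaching the handles}

\begin{proposition}\label{pro:handle}
Let $W$ be a domain of dimension $2j+2k$, and let $W'$ be obtained from $W$ by attaching a handle of index $2j>0$. Then the structure on $W$ extends so as to make $W'$ a domain. The cocore of the handle is a leaf, isomorphic to a standard ball in $\R^{2k}$ with its radial Liouville field. Every other point flows backwards into $\Int W$.
\end{proposition}
\begin{proof}
We first claim that any closed, framed $N\subset Y$ of codimension $2k$ in a cone can be isotoped, with its framing, so as to have a product neighbourhood $(\R\times N)\times\R^{2k}$ as in Lemma \ref{lem:split}. For $k=0$ this is trivial. For $k=1$ it follows from general position, Proposition \ref{pro:transversal} and Lemma \ref{lem:split}. For $k>1$, apply the case $k=1$ to $N'=N\times S^{2k-2}\subset N\times\R^{2k-1}\times\{0\}$, and then the case $k-1$ to $N\times\{\mathrm{pt}\}\subset N'$.

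Apply the claim to the attaching sphere $N=S^{2j-1}$. After pushing $\bd W$ outwards along the flow and shifting $t$, we may assume that $\bd W=\{t=0\}$ near $N$ in the product chart. Identify $(-1,\infty)\times N$ with $\R^{2j}\setminus\{0\}$ by
\[
w\longmapsto\big(|w|^{-2}-1,\ w/|w|\big).
\]
The bivector $\pi_{\R\times N}$ has the form $e^{-t}(\Lambda+\bd_t\wedge R)$, for tensors $\Lambda$ and $R$ on $N$. Since $e^{-t}=e^{1-1/|w|^2}$, it extends to a smooth Poisson structure on $\R^{2j}$ which vanishes to infinite order at the origin. The Liouville field also extends: on $\R^{2j}\times\R^{2k}$ it reads
\begin{equation}\label{eq:handle}
Z(w,z)=\big(-\tfrac12|w|^2w,\ \tfrac12z\big).
\end{equation}
Attach $\{|w|\le1,\ |z|\le\delta\}$ to $W$, for small $\delta$. The field $Z$ points outwards along all faces, so the corners can be rounded. The remaining assertions are read off from the product structure and \eqref{eq:handle}.
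\end{proof}

A {\bf model} is the completion of a domain obtained from a standard ball by finitely many applications of Proposition \ref{pro:handle}. It has one leaf for each handle. That leaf is swept out from the cocore by the flow, so it is isomorphic to the standard $\R^{2k}$ with its radial Liouville field.

\begin{theorem}\label{thm:cells}
For a closed manifold $M$ of dimension other than four, the following are equivalent:
\begin{enumerate}[i)]
\item $M$ has a Poisson structure with finitely many leaves, all contractible;
\item $M$ has a Poisson structure with finitely many leaves, each symplectomorphic to a standard $\R^{2k}$;
\item $M$ is simply connected and $H^{\mathrm{odd}}(M;\Z)=0$.
\end{enumerate}
In dimension four, ii) holds whenever $M$ has a handle decomposition without odd handles.
\end{theorem}
\begin{proof}
Assume i). The other leaves have codimension at least two, so there is a single open leaf, and every loop can be pushed into it. Hence $M$ is simply connected. The compactly supported cohomology of each leaf lies in even degree, so \eqref{eq:filtration} gives $H^{\mathrm{odd}}(M;\Z)=0$.

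Assume iii). Then $\dim M$ is even, and by Poincar\'e duality the homology of $M$ is free and lies in even degrees. If $\dim M\ne4$, it follows that $M$ has a handle decomposition without odd handles \cite{Sm}. By Proposition \ref{pro:handle}, $M$ is then a model. So iii) implies ii), which trivially implies i).
\end{proof}

\begin{example}\label{ex:HP}
\emph{Poisson cell decompositions without complex structures.} Theorem \ref{thm:cells} applies to quaternionic flag manifolds, to the Cayley plane, and to exotic spheres of even dimension. It also applies to quasitoric manifolds, on which Poisson structures of a different kind were recently constructed in \cite{AP}.

Note that $\mathbb{H}P^2$ is not stably complex. Its Pontryagin classes $p_1=2u$ and $p_2=7u^2$ would force $c_4=3u^2$, whereas $c_4$ is congruent modulo $4$ to the signature on a stably complex $8$-manifold. So $\mathbb{H}P^2\times S^2$, which has a Poisson structure with six leaves, is not stably complex even after a point is removed.
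\end{example}

In a model, the Liouville flow on each leaf runs towards the lower-dimensional leaves. The next lemma shows that this property survives pullbacks and gauge transformations. On each leaf $S\simeq\R^{2k}$, we write $\rho=|z|^2$.

\begin{lemma}\label{lem:attract}
Let $X$ be a model, $P$ a compact manifold, and $f\colon P\to X$ a transverse map.
\begin{enumerate}[a)]
\item $P$ has finitely many strata, and $\rho\circ f$ is proper on each of them.
\item Let $L$ be a stratum, and suppose that $\dd\beta$ is admissible along all strata of smaller dimension. Then $Z_P(\rho\circ f)>0$ outside a compact subset of $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a metric on $X$ which is Euclidean, in the coordinates $(w,z)$, on small neighbourhoods of the centres of the handles. By \eqref{eq:handle}, in these neighbourhoods the flow expands lengths at exponential rate at most $\frac12$. A trajectory crosses each handle at most once. So a trajectory which ends in $f(P)$ spends a uniformly bounded time outside these neighbourhoods, and along it $|\dd\phi^t|\le Ce^{t/2}$ for $t\ge0$.

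On a leaf $S$ we have $Z\rho=\rho$, so the vector field $\Ham_\rho$ on $S$ is invariant under the flow. Flowing from $\{\rho=1\}$, we get $|\Ham_\rho|\le C'\rho^{1/2}$ on $f(P)\cap\{\rho\ge1\}$. Consequently, if $f_*v=Z+\pi^\sharp(\xi)$ with $\xi$ bounded, then
\begin{equation}\label{eq:attract}
v(\rho\circ f)=\rho-\xi(\Ham_\rho)>0\qquad\text{for $\rho$ large.}
\end{equation}
The function $\rho\circ f$ is proper on $f^{-1}(S)$, because $\rho$ is proper and $P$ is compact. The points of $L$ where it is large lie close to strata of smaller dimension. So b) follows from \eqref{eq:ZP} and \eqref{eq:attract}.

By transversality, there is a global smooth solution $(v,\xi)$ of $f_*v=Z+\pi^\sharp(\xi)$ with $v$ tangent to $\bd P$. At a minimum of $\rho\circ f$ on a stratum, $v(\rho\circ f)=0$. By \eqref{eq:attract}, all components of the manifold $f^{-1}(S)$ meet a fixed compact subset, which proves a).
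\end{proof}

\section{Handles of arbitrary index}\label{sec:odd}

Throughout this section $X$ is a model.

\subsection{Cobordisms}

A \emph{sutured cobordism} is a compact manifold $U$ whose boundary is the union of two faces $\bd_\pm U$, meeting along a (possibly empty) corner. We use the theorem of Eliashberg and Murphy \cite[Theorem 1.1]{EM} in the sutured setting in which they work \cite[Section 2.1]{EM}.

\begin{theorem}[\cite{EM}]\label{thm:EM}
Let $U$ be a connected sutured cobordism of dimension $2d\ge4$. Let $\sigma$ be a nondegenerate two-form on $U$ which equals $\dd\lambda$ near $\bd U$, where the Liouville field of $\lambda$ points inwards along $\bd_-U$ and outwards along $\bd_+U$. Suppose that each face has an overtwisted component. Then $U$ has a Liouville form $\lambda'$ whose Liouville field points in the same way, which induces the same contact structures on the faces, and such that $\dd\lambda'$ is homotopic to $\sigma$ relative to the boundary (up to a positive factor there).
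\end{theorem}

Complete $U$ to $\widehat U$ by attaching half-symplectizations to both faces. The completions for $\lambda$ and $\lambda'$ are isomorphic outside compact subsets of their interiors. Over the faces this is because a symplectization depends only on the contact structure. Over the corner, it is because the germ of a contact structure along a hypersurface is determined by its restriction, by Moser's argument \cite[Section 2.5]{Ge}. So we may regard $\lambda'$ as a form on $\widehat U$ which equals $\lambda$ outside a compact subset of the interior.

In the next proposition $P$ is an even-dimensional manifold with boundary, which is the union of a compact piece and an end $(-\infty,0]\times N$, with $N$ closed.

\begin{proposition}\label{pro:cobordism}
Let $f\colon P\to X$ be transverse. Let $\eta$ be admissible on $P$, and suppose that $\eta=\dd\beta_0$ and $Z_P=\bd_t$ on the end. Assume that every stratum $L$ meets $\bd P$, and that either:
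\begin{enumerate}[a)]
\item $L$ is a compact disc; or
\item $L$ meets $N$, and $L\cap N$ is overtwisted if $\dim L\ge4$.
\end{enumerate}
Then $\eta$ is homotopic, through admissible forms and with compact support, to a form $\dd\beta$, where $\beta=\beta_0$ for $t\ll0$ and $Z_P$ points outwards along $\bd P$.
\end{proposition}
\begin{proof}
There are finitely many strata, by Lemma \ref{lem:attract}. Let $A$ be the union of those of dimension less than $2d$. Suppose inductively that we have deformed $\eta$, and found $\beta\in\Omega^1(P)$, so that $\beta=\beta_0$ for $t\ll0$, $\eta=\dd\beta$ near $A$, and $Z_P$ points outwards along $A\cap\bd P$. On a stratum $L$ of dimension $2d$, put
\[
\lambda_L=f^*\lambda+\beta,\qquad \sigma=f^*\omega+\eta .
\]
Outside a compact subset of $L$, we have $\sigma=\dd\lambda_L$, and the Liouville field points outwards along $\bd L$.

\medskip\noindent
\emph{Claim. There is a form $\lambda_L'$, equal to $\lambda_L$ outside a compact set, such that $\dd\lambda'_L$ is symplectic and homotopic to $\sigma$ with compact support, and its Liouville field points outwards along all of $\bd L$.}
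\medskip

In case a), take a standard form on the disc with the orientation of $\sigma$.

In case b), choose an outward vector field $v$ near $\bd L$ which equals $Z_P$ outside a compact set. Then $(\iota_v\sigma,\sigma)$ restricts to an almost contact structure on $\bd L$. By Theorem \ref{thm:contact} a) it is homotopic to that of a contact form $\alpha$, which equals $\lambda_L$ outside a compact set, and is overtwisted if $d\geq2$. (For $d=1$ the existence of $\alpha$ is obvious.) After compactly supported changes, we may thus assume that $\lambda_L=e^s\alpha$ and $\sigma=\dd\lambda_L$ on a collar where $v=\bd_s$. Let $\widehat L=L\cup[0,\infty)\times\bd L$. We first find a compactly supported modification of $\lambda_L$ on $\widehat L$ which is a Liouville form in the class of $\sigma$.

If $d=1$, the added cylinder has infinite area. Multiplying $\sigma$ by a positive function, equal to $1$ outside a compact set, we can therefore arrange that $\int(\sigma-\dd\lambda_L)=0$. Then $\sigma-\dd\lambda_L$ has a compactly supported primitive, as required.

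If $d\ge2$, choose $T$ so that $\sigma=\dd\lambda_L$ and $\beta=\beta_0$ for $t\le-T+1$. Remove the part $t<-T$ of the end, and apply Lemma \ref{lem:attract} to what remains of $P$. For $c$ large and generic, the set $\{\rho\circ f\le c\}$ in what remains of $L$ is a compact manifold with corners, and $Z_P(\rho\circ f)>0$ wherever $\rho\circ f\geq c$. Since $L$ is connected, we may take $c$ so large that a single component $U$ contains the support of $\sigma-\dd\lambda_L$, an overtwisted disc in $\{t=-T\}$, and an overtwisted disc in $\bd L$.

The Liouville field enters $U$ along $\{t=-T\}$, and exits along $\bd L$ and $\{\rho\circ f=c\}$. After rounding the corner between the last two faces, Theorem \ref{thm:EM} applies. Trajectories in $\widehat L$ which leave $U$ never return. They are defined for all time, because $Z_P$ is smooth near $A$ and tangent to the strata. So the flow embeds $\widehat U$ in $\widehat L$, and we obtain the required modification.

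For any $d$, the modification and the homotopy are supported in the interior of $L_h=L\cup\{0\le s\le h\}$, for some compactly supported function $h\geq0$ on $\bd L$. Pulling back by a compactly supported stretching $L\to L_h$ proves the claim.

\medskip
Extend $\lambda'_L-\lambda_L$ to a compactly supported form on $P\setminus A$, and add it to $\beta$. Extend the homotopy of $\sigma$ to an admissible homotopy of $\eta$, by Remark \ref{rem:tools} a). The new forms $\eta$ and $\dd\beta$ agree on $TL$, so all their convex combinations are admissible along $L$. Cutting off once more, we get $\eta=\dd\beta$ near $A\cup L$. The strata of dimension $2d$ are disjoint closed subsets of $P\setminus A$, so they can be treated independently. This completes the inductive step.
\end{proof}

\subsection{Convex neighbourhoods}

Now let $V$ be the interior of a compact, simply connected manifold of dimension $2n\ge6$. Fix a transverse map $f$ from that manifold to $X$, and assume that $V$ has an admissible two-form.

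\begin{definition}
A compact submanifold $W\subset V$ of codimension zero is {\bf convex} if there is an admissible form $\eta$ on all of $V$ which equals $\dd\beta$ near $W$, for a form $\beta$ whose Liouville field $Z_V$ points outwards along $\bd W$.
\end{definition}

By Lemmas \ref{lem:induced} and \ref{lem:attract}, a convex $W$ is a domain with finitely many leaves.

\begin{lemma}\label{lem:thicken}
Let $W$ be convex. Let $P_0\subset V\setminus\Int W$ be a compact, framed, transverse submanifold of codimension two, with $\bd P_0=N\sqcup N_+$, which meets $\bd W$ transversally and exactly along $N$. Assume that every stratum of $P_0$ meets $N_+$, and either meets $N$ or is a compact disc. Then a regular neighbourhood of $W\cup P_0$ is isotopic to a convex submanifold which meets every stratum met by $W\cup P_0$.
\end{lemma}
\begin{proof}
\emph{The structure on the submanifold.} By Proposition \ref{pro:transversal}, after moving $P_0$ by an isotopy which preserves $W$ and the strata, $N$ is positive and its strata of dimension at least $3$ are overtwisted. Choose a collar vector field for $\bd W$ which is tangent to $P_0$ and to the strata. Interpolating linearly between it and $Z_V$ gives another such isotopy, after which $P_0$ is tangent to $Z_V$ near $N$. Let $P$ be the union of $P_0$ and $(-\infty,0]\times N\subset W$.

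Apply Lemma \ref{lem:formal} to the strata of $P$ in order of increasing dimension, cutting off each time. This deforms $\eta$, away from $W$, until every stratum of $P$ is nondegenerate for $f^*\omega+\eta$, with the coorientation given by the framing. Proposition \ref{pro:cobordism} now gives an admissible homotopy $\eta_s$ on $P$, from $\eta|_P$ to $\dd\beta_P$. For some $T>1$, the homotopy is constant and $\beta_P=\beta|_P$ where $t\le-T+1$. Replace $W$ by $\phi^{-T}(W)$, which meets the same strata, and discard the part $t<-T$ of $P$.

\medskip
\emph{Extension to a neighbourhood.} Let $x,y$ be defining functions for $P$, compatible with the coorientation, which near $W$ are the coordinates of Lemma \ref{lem:split}. Extend $\eta_s$ to forms $\widetilde\eta_s$ near $W\cup P$, with $\widetilde\eta_0=\eta$ and $\widetilde\eta_1=\dd\widetilde\beta$. We take $\widetilde\beta$ to restrict to $\beta_P$, and we take $\widetilde\eta_s=\eta$ and $\widetilde\beta=\beta$ near $W$.

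At a point of $P$, the tangent space to the stratum of $V$ is the sum of that of $P$ and its orthogonal for $f^*\omega+\widetilde\eta_s$. On the orthogonal this form equals $\nu_s\,\dd x\wedge\dd y$, and $\widetilde\eta_s$ is admissible exactly where $\nu_s\neq0$.

The function $\nu_s$ is continuous on $[0,1]\times P$, even across strata. Indeed, let $D_s$ be the gauge transform of $f^!\mathrm{Gr}(\pi)$ by $\widetilde\eta_s$. The submanifold $P$ is transverse, and $D_s$ pulls back to the graph of a bivector on $P$. So $D_s\cap(TV\oplus N^*P)$ is a vector bundle of rank two which projects isomorphically onto the normal bundle $NP$. Up to sign, $\nu_s$ is the coefficient of the resulting map $NP\to N^*P$.

We have $\nu_0>0$. Let $\chi\geq0$ be a function which vanishes near $W$ and equals $1$ on the support of the homotopy. Adding $\dd(\kappa\chi x\,\dd y)$, for a constant $\kappa$, increases $\nu_s$ by $\kappa\chi$. So we first raise $\kappa$ from $0$ to a large value, and then let $s$ run from $0$ to $1$. This homotopy is admissible along $W\cup P$. Cutting it off, we may assume that $\eta=\dd\beta$ near $W\cup P$, where $\beta$ restricts to $\beta_P$ and $P$ is a Poisson transversal.

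\medskip
\emph{Convexity.} Rescale $y$, away from $W$, so that $\{x,y\}=1$ along $P$. Adding $\dd h$ to $\beta$ leaves the Poisson structure unchanged, and changes $Z_V$ by $\pm\Ham_h$. Taking $h$ linear in $(x,y)$, with coefficients functions on $P$, we make $Z_V$ tangent to $P$. It then equals $Z_P$ there.

The identity $\mathscr{L}_{Z_V}\pi_V=-\pi_V$, evaluated on $(\dd x,\dd y)$ along $P$, shows that the linear part of $(Z_Vx,Z_Vy)$ in $(x,y)$ has trace $1$. Taking $h$ quadratic in $(x,y)$, we remove its traceless part. Both functions $h$ vanish near $W$, by Lemma \ref{lem:split}. Now
\[
Z_V(x^2+y^2)=x^2+y^2+O(|x|^3+|y|^3).
\]
So for small $\delta$, the field $Z_V$ points outwards along all faces of the union of $W$ with the tube $\{x^2+y^2\le\delta^2\}$ over $P$. Rounding the corners concludes the proof.
\end{proof}

\begin{lemma}\label{lem:disc}
Let $W$ be a connected, convex handlebody with handles of index at most $2n-3$. Let $C\subset V\setminus\Int W$ be a transverse disc of dimension $1\le i\le2n-3$, attached to $\bd W$ transversally along its boundary. If $i\geq3$, assume that $W$ meets all strata of codimension less than $i$. Then a regular neighbourhood of $W\cup C$ is isotopic to a convex submanifold which meets every stratum met by $W\cup C$.
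\end{lemma}
\begin{proof}
First let $C$ be any compact, framed, transverse submanifold of dimension $i$, attached along its boundary, such that
\begin{equation}\label{eq:strata}
\text{every stratum of $C$ of positive dimension meets $\bd C$.}
\end{equation}
Put $m=2n-2-i\ge1$. Choose a tubular neighbourhood $C\times\R^{m+2}$ in $V\setminus\Int W$, and a collar of $\bd C$, in which the strata are products. Let $g\colon C\to[-2,0]$ be a monotone function of the collar coordinate which equals $-2$ near $\bd C$, vanishes outside the collar, and has $-1$ as a regular value. With $S^m\subset\R^{m+1}\subset\R^{m+2}$ and $u_0$ the height function on $S^m$, set
\[
P_0=\{(q,u)\in C\times S^m\mid u_0\ge g(q)\}.
\]
This is framed and transverse, with $N=\bd C\times S^m$ and $N_+=\{u_0=g\}$. There is one stratum of $P_0$ over each stratum of $C$. Over a point it is a hemisphere, and otherwise it meets both $N$ and $N_+$, by \eqref{eq:strata}. Since $W\cup P_0$ collapses onto the union of $W$ with a parallel copy of $C$, Lemma \ref{lem:thicken} gives the conclusion. This covers discs of dimension $i\le2$, for which \eqref{eq:strata} is automatic.

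Now let $C$ be a disc with $i\geq3$. In each of the finitely many strata of $C$ which violate \eqref{eq:strata}, choose a point. The stratum of $V$ through that point has codimension less than $i$. So it contains an arc from the point to $\bd W$, and by general position we may take these arcs disjoint from each other and, apart from their endpoints, from $W\cup C$.

Around each arc take a flow box $[-1,2]\times D^{2n-1}$ in which the strata are products, $W=\{s\le0\}$ and $C=\{1\}\times D^i$. Push $C$ in the direction $-\bd_s$, by a generic radial bump function, until a small ball around the chosen point lies in $W$. This preserves the strata. Let $C'$ be the part of the displaced disc outside $\Int W$. A stratum of $C'$ which misses $\bd C'$ is a stratum of $C$ which misses $\bd C$ and the balls, so it is a point. Hence the first case applies to $C'$.

A regular neighbourhood of $W\cup C'$ is obtained from a regular neighbourhood $R$ of $W\cup C$ by adding a $1$-handle along each arc. The spine of $R$ has codimension at least three, so $\bd R$ is connected and $V\setminus\Int R$ is simply connected. Therefore the $1$-handles are cancelled by $2$-handles embedded in $V$, which we attach by the case $i=2$.
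\end{proof}

\begin{proposition}\label{pro:convex}
Every handlebody $W\subset V$ with one $0$-handle, and with handles of index at most $2n-3$, is isotopic to a convex one.
\end{proposition}
\begin{proof}
The manifold $V$ has finitely many strata, exactly one of which is open. A Darboux ball in the open stratum is convex, for a suitable $\beta$. Suppose that we have a convex ball which meets all strata of codimension less than $2c$, where $2\le2c\le2n-4$, and let $L$ be a stratum of codimension $2c$. By Lemma \ref{lem:disc} we may attach a trivial handle of index $2c-1$, and then a cancelling handle of index $2c$. If $L$ is not met after the first step, we choose the core of the second handle to pass through a point of $L$. The result is a convex ball which meets $L$ as well.

In this way we obtain a convex ball which meets all strata of codimension at most $2n-4$. Take it as the $0$-handle of $W$, and attach the other handles one at a time, in general position, by Lemma \ref{lem:disc}.
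\end{proof}

\section{Poisson structures with finitely many leaves}

\begin{theorem}\label{thm:main}
For a closed, simply connected manifold $M$ of dimension other than four, the following are equivalent:
\begin{enumerate}[i)]
\item $M$ carries a Poisson structure with finitely many leaves and no holonomy;
\item $M$ is even-dimensional and $\MU$-orientable;
\item $M$ is even-dimensional, and receives a map of degree one from a closed, stably complex manifold.
\end{enumerate}
The Poisson structure in i) may then be taken to be exact.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:necessary} and Proposition \ref{pro:even}, it remains to show that ii) implies i). Theorem \ref{thm:cells} covers dimensions less than four, so let $\dim M=2n\ge6$.

\medskip
\emph{The map to a model.} By Proposition \ref{pro:even}, $TM$ is pulled back from a bundle $E$ over a finite complex with even cells. Thicken this complex, in a Euclidean space of large even dimension, to a handlebody with one handle for each cell. The disc bundle of $E$ over it is an even-dimensional handlebody with even handles. By Proposition \ref{pro:handle} it is a domain, and its completion is a model $X$. We have a map $f_0\colon M\to X$ for which $f_0^*TX$ is stably isomorphic to $TM$.

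Apply Lemma \ref{lem:coframes} to $X$ with $j=n$, and deform $f_0$ into $U_n$. The annihilator $F_n^\circ\subset TX$ has rank $2n$, and its pullback is stably isomorphic to $TM$. The complement of a point in $M$ has homotopy dimension less than $2n$, so over it the two bundles are isomorphic. Such an isomorphism is a formal solution to the following relation on maps to $X$: the differential is injective, and $\pi$ is nondegenerate on the annihilator of its image. This relation is open, and invariant under diffeomorphisms of the source. By Gromov's $h$-principle for open manifolds \cite[Section 7.2]{EMi}, it has a solution $f\colon M\setminus\{\mathrm{pt}\}\to X$. Then $f$ is transverse, and $\eta=0$ is admissible. Let $V$ be the complement of a small closed ball around the point, with transverse boundary.

\medskip
\emph{The Poisson structure.} By \cite{Sm}, $M$ has a handle decomposition with one $0$-handle, one $2n$-handle, and no handles of index $1$ or $2n-1$. Let $W\subset V$ be the union of the handles of index at most $2n-3$. By Proposition \ref{pro:convex} we may assume that $W$ is convex, and hence a domain with finitely many leaves. The remaining handles have index $2n-2$ or $2n$. By Proposition \ref{pro:handle}, the structure extends to a Poisson-Liouville structure on $M$, with one new leaf for each of them.

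\medskip
\emph{Holonomy.} The new leaves are planes and a point, so their isotropy groups are connected. The leaves of $X$ are simply connected too, so $\Hh(X)$ has connected isotropy groups. The Poisson structure on $\Int W$ is a gauge transform of $f^!\mathrm{Gr}(\pi)$. Its Lie algebroid is therefore integrated by the pullback of $\Hh(X)$ under $f$, which has the same isotropy groups as $\Hh(X)$. Thus $\Int W$ has no holonomy. Neither do the open sets $O_T=\phi^T(\Int W)$, as the flow only rescales the Poisson structure.

Let $h$ be an isotropy element of $\Hh(M)$ over one of the old leaves, and join it to the unit by a path in the source fibre. The targets of this path form a compact subset of the leaf, so they lie in $O_T$ for $T$ large. Then $h$ belongs to the source-connected part of $\Hh(M)|_{O_T}$, which is $\Hh(O_T)$. Hence $h$ is joined to the unit within its isotropy group.
\end{proof}

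\begin{corollary}\label{cor:low}
A closed, simply connected manifold $M$ of dimension $6$, $8$ or $10$ carries a Poisson structure with finitely many leaves exactly when $\mathrm{W}_3(M)=0$ and $\mathrm{W}_7(M)=0$. In dimensions $6$ and $8$, this just says that $M$ is $\mathrm{spin}^c$.
\end{corollary}
\begin{proof}
The conditions are necessary by Theorem \ref{thm:SW}, and $H^7(M;\Z)=0$ in dimensions $6$ and $8$. Conversely, $\mathrm{W}_7$ is the obstruction to writing $TM$, over the $7$-skeleton, as the sum of a trivial bundle and a bundle $E$ of rank $6$. If $\mathrm{W}_3=0$ as well, then $E$ is $\mathrm{spin}^c$. Its positive spinor bundle has real rank $8$, so it has a nowhere vanishing section over the $7$-skeleton, and such a section defines a complex structure on $E$. Thus $TM$ is $\MU$-orientable over the $7$-skeleton. The remaining obstructions \eqref{eq:obstructions} lie in odd degrees at least $9$, where the cohomology of $M$ vanishes. So Theorem \ref{thm:main} applies.
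\end{proof}

\end{document}
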